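\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spt}{spt}

\title{Curvature and speed bounds for the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a priori estimates for the curvature and the speed of the free boundary in the one-phase Stefan problem, in every dimension and uniformly up to the singular set. The mean curvature $H$ of the ice is bounded below. Where $H$ is large, the ice is asymptotically convex, and for $n\ge3$ the front moves with speed at most $CH(\log H)^{-2/(n-2)}$. Melting balls attain this rate. We prove the corresponding estimates, without a rate, for parabolic obstacle problems with variable coefficients and no monotonicity in time. In particular, a contact set never recedes faster than mean curvature flow with a bounded forcing term. The stationary case contains the recent mean curvature bound of Colombo and Franceschini.
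\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

\subsection{}
Let $n\ge2$ and $Q_r:=B_r\times(-r^2,0]\subset\R^n\times\R$. A bounded function $u$ solves the one-phase Stefan problem if
\begin{equation}\label{eq:stefan}
\Delta u-\de_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad \de_tu\ge0\qquad\text{in }Q_1.
\end{equation}
This is Duvaut's formulation of the melting of ice. The temperature is $\theta:=\de_tu$, the ice is $\{u=0\}$, and the \emph{free boundary} $\Gamma:=\de\{u>0\}$ is the melting front. The time-independent solutions are those of the classical obstacle problem.

By \cite{Caf77,KN77}, the front is smooth outside a closed set of singular points, where the ice has zero density. The size and structure of this set are studied in \cite{LM15,FRS24,Col25,MR26}, and rates of extinction in \cite{HV97,HR19,FRT25,KW26}. However, the estimates at regular points degenerate as one approaches the singular set. The temperature is known to have a logarithmic modulus of continuity \cite{CF79}, but this does not control its gradient, which is the speed of the front.

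To fix the signs, call $X_0=(x_0,t_0)\in\Gamma$ \emph{regular}, with normal $\nu$, if $r^{-2}u(x_0+rx,t_0+r^2t)$ converges to a positive multiple of $(x\cdot\nu)_+^2$ along some sequence $r\downarrow0$. Take $X_0=0$ and $\nu=e_n$. For $t\le0$, up to an error $o(|x|^2+|t|)$ in the variable $x_n$, the ice is
\begin{equation}\label{eq:jet}
\big\{x_n\le-\tfrac12x'\cdot Ax'-Vt\big\}
\end{equation}
(see Lemma~\ref{lem:flat}). Thus $A$ is the second fundamental form, $H:=\tr A$ is the mean curvature, and $V$ is the normal speed. Convex ice has $A\ge0$, receding ice has $V>0$, and mean curvature flow is the law $V=H$.

For stationary solutions, Colombo and Franceschini \cite{CoF26} recently proved the a priori bound $H\ge-C$. It had been suggested by Spruck, after work of Schaeffer in the plane \cite{Sch77}. They point out that this is a local constraint on a hypersurface which satisfies no local equation. We address the corresponding question for the evolution:
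\begin{gather*}
\text{\itshape Which local inequalities between speed and curvature}\\
\text{\itshape does a melting front satisfy, uniformly up to its singularities?}
\end{gather*}
Neither $V$ nor $H$ can be bounded above.

\begin{example}\label{ex:ball}
There are solutions for which the ice is a ball that vanishes at time $T$, with radius $R(t)$ satisfying
\[
\frac{R(t)^2}{T-t}\simeq
\begin{cases}
|\log(T-t)|^{-2/(n-2)}&\text{if }n\ge3,\\
\exp\big(-\sqrt{2|\log(T-t)|}\,\big)&\text{if }n=2,
\end{cases}
\]
see \cite{HV97,HR19}. Here $H=(n-1)/R$ and $V/H=-(R^2)'/(2n-2)$. By the mean value theorem, along a sequence of times $t\uparrow T$ we have $V\ge cH(\log H)^{-2/(n-2)}$ if $n\ge3$, and $V\ge H\exp(-C\sqrt{\log H})$ if $n=2$.
\end{example}

Our main result says that no front is faster than this. For $K\ge1$ set
\[
\omega(K):=(1+\log K)^{-2/(n-2)}\ \text{ if }n\ge3,\qquad
\omega(K):=\exp\big(-c_0\sqrt{\log K}\big)\ \text{ if }n=2,
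\]
where $c_0>0$ is a small numerical constant.

\begin{theorem}\label{thm:stefan}
Let $u$ solve \eqref{eq:stefan}. At every regular point of $\Gamma\cap Q_{1/2}$:
\begin{enumerate}
\item[(i)] $H\ge-C$, and $A\ge-(\eta H+C_\eta)\id$ for every $\eta>0$;
\item[(ii)] $V\le C$ if $H\le1$, and $V\le CH\,\omega(H)$ if $H\ge1$.
\end{enumerate}
The constant $C$ depends only on $n$ and $\|u\|_{L^\infty(Q_1)}$, and $C_\eta$ depends also on $\eta$.
\end{theorem}

By Example~\ref{ex:ball}, the bound (ii) is optimal in every dimension, except for the value of $c_0$ when $n=2$. To our knowledge, these are the first curvature or speed estimates for general solutions of \eqref{eq:stefan} that hold uniformly up to the singular set.

Monotonicity in time is needed only for the rate in (ii). Consider the general parabolic obstacle problem
\begin{equation}\label{eq:general}
a^{ij}\de_{ij}u+b^i\de_iu+b^0u-\de_tu=f\chi_{\{u>0\}},\qquad u\ge0\qquad\text{in }Q_1,
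\end{equation}
where $u$ is bounded and, for some $\mu>0$ and $\alpha\in(0,1)$,
\begin{equation}\label{eq:data}
\mu\id\le(a^{ij})\le\mu^{-1}\id,\qquad f\ge\mu,\qquad a^{ij},f\in C^{1+\alpha},\qquad b^i,b^0\in C^\alpha.
\end{equation}
The H\"older spaces are the parabolic ones, and all data may depend on $(x,t)$. This setting includes optimal stopping of nondegenerate diffusions and the obstacle formulation of the supercooled Stefan problem \cite{EKM25}. We call a constant \emph{universal} if it depends only on $n$, $\mu$, $\alpha$, the norms in \eqref{eq:data}, and $\|u\|_{L^\infty(Q_1)}$.

\begin{theorem}\label{thm:general}
Let $u$ solve \eqref{eq:general}, and let $X_0\in\Gamma\cap Q_{1/2}$ be a regular point with normal $\nu$. Then at $X_0$, for every $\eta>0$,
\begin{equation}\label{eq:pinching}
V\le\eta(H-V)+C_\eta,\qquad A\ge-\big(\eta(H-V)+C_\eta\big)\id,
\end{equation}
and
\begin{equation}\label{eq:mcf}
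V\le H+C,\qquad |A|+|V|\le C\big(1+(H-V)_+\big).
\end{equation}
Moreover, for all $X=(x,t)\in Q_{1/4}$ with $x\cdot\nu\ge0$,
\begin{equation}\label{eq:cubic}
\Big|u(X_0+X)-\frac{f(X_0)\,(x\cdot\nu)^2}{2a^{ij}(X_0)\nu_i\nu_j}\Big|\le C\big(1+(H-V)_+\big)\big(|x|^2+|t|\big)^{3/2}.
\end{equation}
Here $C$ is universal, and $C_\eta$ depends also on $\eta$.
\end{theorem}

The first inequality in \eqref{eq:mcf} holds on the whole free boundary in the viscosity sense.

\begin{corollary}\label{cor:viscosity}
Let $u$ solve \eqref{eq:general}, and let $E\subset\R^n\times\R$ be an open set with $C^2$ boundary. Suppose that $\de E$ passes through $X_0\in\Gamma\cap Q_{1/2}$, that its normal there is not parallel to the time axis, and that $u=0$ in $E\cap(X_0+Q_\rho)$ for some $\rho>0$. Define $V_E$ and $H_E$ at $X_0$ as in \eqref{eq:jet}. Then $V_E\le H_E+C$, with $C$ universal. If $u$ solves \eqref{eq:stefan}, then also $H_E\ge-C$.
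\end{corollary}

\begin{remark}[Geometric interpretation]
Theorem~\ref{thm:stefan}(i) has the form of the convexity estimate for mean convex mean curvature flow \cite{HS99,Whi03}. Here no mean convexity is assumed and the equation contains no surface tension. Estimate \eqref{eq:cubic} says that $H$ at a single point controls the solution on the water side at all scales. Passing to the limit in \eqref{eq:cubic}, one sees that $H\to+\infty$ as regular points approach a singular point of \eqref{eq:stefan} whose blow-up polynomial has rank at least two.
\end{remark}

\begin{remark}[The stationary case]
For time-independent solutions $V=0$, and $u$ is bounded near $\Gamma$ in terms of the data alone. So Corollary~\ref{cor:viscosity} contains \cite[Theorem 1.1]{CoF26}, where $H$ has the opposite sign, and extends it to variable coefficients. Our proof does not use that result. We do not pursue a parabolic version of the interior semiconvexity estimate \cite[Theorem 1.2]{CoF26}.
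\end{remark}

\begin{remark}[On the convexity estimate]
Neither inequality in \eqref{eq:pinching} holds with $\eta=0$. For the first, see Example~\ref{ex:ball}. For the second, see the example of Figalli and Serra \cite{FS19} discussed in \cite[Example 1.1]{CoF26}. For solutions of \eqref{eq:stefan} with $\theta>0$ in $\{u>0\}$, it is shown in \cite[Section 3]{FRS24} that $(D^2u)_-\le C_u\theta$ in the interior, with a constant depending on the solution. This gives $A\ge-C_uV\id$. Together with Theorem~\ref{thm:stefan}(ii), it yields $A\ge-C_uH\omega(H)\id$ where $H\ge1$.
\end{remark}

\subsection{About the proof}
Consider the heat operator with $f\equiv1$, and a regular point at the origin with normal $e_n$. Then $\de_n^3u(0)=V-H$, so $V\le H+C$ is a one-sided bound on one third derivative. Let $w:=u-\frac12x_n^2$ and let $G$ be the heat kernel. If $w$ were caloric in $\{x_n>0\}$ and grew slowly, we would have
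\[
H-V=\frac32\int_0^\infty\int_{\{x_n=0\}}w(x,-\tau)\,G(x,\tau)\,dx'\,\frac{d\tau}{\tau^2}.
\]
This is nonnegative, because $w=u\ge0$ on the hyperplane. The identity is spoiled by the ice that crosses the tangent plane. However, if $|w|\le\delta r^2$ in $Q_r$, the error at scale $r$ is only of order $\delta^2/r$.

Since this error is quadratic in $\delta$, we can blow up at a scale where $\delta/r$ is maximal. If this maximum is large, the limit is either an ancient solution of the obstacle problem, or a solution of its linearization at $\frac12x_n^2$. In the second case it grows at most cubically, and it inherits a sign for its third moment. Testing with a kernel that satisfies a Robin condition, we show that it in fact grows quadratically (Proposition~\ref{prop:liouville}). In both cases the limit is convex along $\{x_n=0\}$ and nonincreasing in time, which gives \eqref{eq:pinching}.

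For the rate in Theorem~\ref{thm:stefan}(ii), we use a second moment to show that $\delta$ essentially cannot decrease at small scales (Proposition~\ref{prop:reverse}). We then follow the decay of the temperature through about $\log H$ dyadic scales.

Several ideas come from earlier work. Explicit test functions were used to exclude frequencies in $(2,3)$ for the thin obstacle problem by Franceschini and Savin \cite{FrS24}, and in the parabolic case by Colombo \cite{Col25}. Our moment formulas are quantitative relatives of that argument. They take the place of the frequency formulas and epiperimetric inequalities of \cite{CoF26}. Linearizing at $\frac12x_n^2$, and splitting a thin contact set into two regular sheets, follow \cite{FS19,SY23,CoF26}. The decay of the temperature is obtained by an iteration of the kind introduced in \cite{CF79}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains barriers, the expansion at regular points, and the two classes of limits. In Section~\ref{sec:model} we prove Theorem~\ref{thm:general} for the heat operator, allowing a small error in the right-hand side. Section~\ref{sec:rate} proves Theorem~\ref{thm:stefan}. In Section~\ref{sec:general} we reduce \eqref{eq:general} to the setting of Section~\ref{sec:model}.

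\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Notation and normalized solutions}
We write $X=(x,t)$, $x=(x',x_n)$, and
\[
rX:=(rx,r^2t),\qquad |X|:=\max\{|x|,|t|^{1/2}\},\qquad L:=\Delta-\de_t,\qquad \Pi:=\{x_n=0\}.
\]
We set $Q_r(X_0):=X_0+Q_r$, $Q_r^+:=Q_r\cap\{x_n\ge0\}$ and $Q_\infty:=\R^n\times(-\infty,0]$. With $s_\pm:=\max\{\pm s,0\}$, we define
\[
U_{a,b}:=\tfrac12(x_n-a)_+^2+\tfrac12(x_n-b)_-^2\qquad\text{for }-\infty\le b\le a\le\infty.
\]
The letters $C$ and $c$ denote positive universal constants. We may assume $\alpha\le\frac12$.

Solutions of \eqref{eq:general} satisfy the optimal regularity estimate
\begin{equation}\label{eq:optimal}
|D^2u|+|\de_tu|\le C\qquad\text{in }Q_{3/4},
\end{equation}
see \cite{Caf77} and, for variable coefficients, \cite{FNPP10}. They are also nondegenerate: $\sup_{Q_r(X_0)}u\ge cr^2$ for $X_0\in\Gamma$ and small $r$. In particular, every point of $\Gamma$ is approached by $\{u>0\}$ from the past.

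Until Section~\ref{sec:general}, a \emph{solution} is a function $u\ge0$, with $D^2u$ and $\de_tu$ locally bounded, such that
\[
Lu=g\chi_{\{u>0\}}
\]
for a bounded measurable $g$. A solution in $Q_1$ is \emph{normalized} if
\begin{equation}\label{eq:normalized}
u(0)=0,\qquad |g-1|\le|X|^{1+\alpha},\qquad |D^2u|+|\de_tu|\le M,
\end{equation}
where $M$ is a fixed universal constant. For such $u$ and $r\in(0,1]$ we set
\[
w:=u-\tfrac12x_n^2,\qquad \delta(r):=r^{-2}\sup_{Q_r}|w|.
\]
The function $\delta$ is continuous and universally bounded. An \emph{ancient solution} is a solution in $Q_\infty$ with $g\equiv1$, $u(0)=0$, and $D^2u$, $\de_tu$ bounded. If $u_j$ are normalized and $r_j\to0$, then a subsequence of $r_j^{-2}u_j(r_j\,\cdot)$ converges locally uniformly to an ancient solution.

\subsection{Some facts on the parabolic obstacle problem}
Let $u$ be a solution with $|g-1|\le\eps$. If $\bar u\ge0$ and $L\bar u\le1+\eps$, then $u>0$ on the open set $\{u>\bar u\}$. Therefore
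\begin{equation}\label{eq:difference}
L(u-\bar u)_+\ge-2\eps.
\end{equation}
We will apply this when $\bar u$ is a translate of $u$, or an average of two translates.

\begin{lemma}[Barriers]\label{lem:barrier}
There is $C_1=C_1(n)$ with the following property. Let $u$ be a solution in $Q_1$ with $|g-1|\le\eps$, and let $a,b\in[-1,1]$.
\begin{enumerate}
\item[(i)] If $u\ge\frac12(x_n-a)_+^2-\eps$ in $Q_1$, then $u\ge\frac12(x_n-a-C_1\eps)_+^2$ in $Q_{3/4}$.
\item[(ii)] If $u\le U_{a,b}+\eps$ in $Q_1$ and $a-b\ge2C_1\eps$, then $u\le U_{a-C_1\eps,\,b+C_1\eps}$ in $Q_{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $k:=16(2n+1)+1$ and $C_1:=4k$. Fix $X_0\in Q_{3/4}$ and let $q:=|x-x_0|^2+t_0-t$. Then $Lq=2n+1$, and $16q\ge1$ on the parabolic boundary of $Q_{1/4}(X_0)$.

For (i), we work in $Q_{1/4}(X_0)\cap\{x_n>a+C_1\eps\}$ with
\[
B:=\tfrac12(1+k\eps)(x_n-a-C_1\eps)^2-16\eps q.
\]
We have $LB=1+\eps\ge Lu$. Also $B\le u$ on the parabolic boundary, since $(1+k\eps)(s-C_1\eps)^2\le s^2$ for $C_1\eps\le s\le2$. Hence $u(X_0)\ge B(X_0)$ if $X_0$ lies in this region. Otherwise there is nothing to prove.

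For (ii), we work in $Q_{1/4}(X_0)$ with
\[
B:=(1-k\eps)U_{a-C_1\eps,\,b+C_1\eps}+16\eps q\ge0.
\]
We have $LB\le1-\eps\le Lu$ in $\{u>B\}$. Also $B\ge u$ on the parabolic boundary, since $k\eps\le\frac14$ and $(1-k\eps)(s+C_1\eps)^2\ge s^2$ for $0\le s\le2$. Hence $u(X_0)\le B(X_0)$.
\end{proof}

Taking $b=-1$ in (ii) gives the upper bound for solutions close to $\frac12(x_n-a)_+^2$. Applying (i) on both sides of $\Pi$, we find that normalized solutions satisfy
\begin{equation}\label{eq:strip}
\{u=0\}\cap Q_{3r/4}\subset\Big\{|x_n|\le C_1r\Big(\delta(r)+\sup_{Q_r}|g-1|\Big)\Big\}.
\end{equation}

\subsection{Regular points}
The regularity of $\Gamma$ at flat points is classical \cite{Caf77,CPS04,LM15}. We need a pointwise version, which is linear in the flatness and allows a rough $g$. We prove it by improvement of flatness, in the spirit of \cite{DS11}. Given $(A,V)$, set
\[
\gamma:=-\tfrac12x'\cdot Ax'-Vt,\qquad P_{A,V}:=-x_n\gamma+\tfrac16(V-\tr A)x_n^3.
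\]
The $P_{A,V}$ are exactly the caloric polynomials that are odd in $x_n$ and parabolically homogeneous of degree three.

\begin{lemma}\label{lem:flat}
There is a universal $\eps_0>0$ with the following property. Let $u$ be a solution in $Q_1$ with $0\in\Gamma$ and
\[
|u-\tfrac12(x_n)_+^2|\le\eps\le\eps_0,\qquad |g-1|\le\eps|X|^{1+\alpha}.
\]
Then $0$ is regular. After a rotation taking its normal to $e_n$, there is a pair $(A,V)$ with $|A|+|V|\le C\eps$ such that
\begin{equation}\label{eq:expansion}
|u-\tfrac12x_n^2-P_{A,V}|\le C\eps|X|^{3+\alpha}\qquad\text{in }Q_1^+,
\end{equation}
and, in $Q_1$,
\begin{equation}\label{eq:graph}
u>0\ \text{ if }x_n>\gamma+C|X|^{2+\alpha/2},\qquad u=0\ \text{ if }x_n<\gamma-C|X|^{2+\alpha/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} By Lemma~\ref{lem:barrier},
\[
\tfrac12(x_n-C_1\eps)_+^2\le u\le\tfrac12(x_n+C_1\eps)_+^2\qquad\text{in }Q_{3/4}.
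\]
In particular $u\le C\eps^2$ for $x_n\le0$. Let $w:=u-\frac12x_n^2$, and let $h$ be the caloric function in $Q_{3/4}^+$ with boundary values $w(x,t)-w(x',0,t)$. We extend $h$ oddly across $\Pi$. Then $|w-h|\le C\eps^2$ on the parabolic boundary of $Q^+_{3/4}$, and
\[
|L(w-h)|\le|g-1|+\chi_{\{0<x_n<C_1\eps\}}.
\]
The solution of $\phi''=-\chi_{(0,C_1\eps)}$ with $\phi(0)=\phi'(1)=0$ is bounded by $C\eps^2$. So the maximum principle gives
\begin{equation}\label{eq:linear}
|w-h|\le C\big(\eps^2+\sup|g-1|\big)\qquad\text{in }Q_{3/4}^+.
\end{equation}

\textbf{Step 2.} Let $\lambda>0$ be a small universal number. Replacing $\eps$ by $\lambda^{-3}\eps$ and decreasing $\eps_0$, we may assume that $\eps\le\lambda^3$ and $|g-1|\le\lambda^3\eps|X|^{1+\alpha}$. We have $h=x_n(a+b\cdot x')+O(\eps|X|^3)$ with $|a|+|b|\le C\eps$. With $\nu:=(b,1)/|(b,1)|$, Step 1 gives
\[
|u-\tfrac12(x\cdot\nu+a)_+^2|\le C\lambda^3\eps\qquad\text{in }Q_\lambda.
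\]
Since $0\in\Gamma$, Lemma~\ref{lem:barrier} at scale $\lambda$ forces $|a|\le C\lambda^2\eps$. Thus, if $\lambda$ is small,
\[
|u-\tfrac12(x\cdot\nu)_+^2|\le C\lambda^3\eps\le\lambda^{2+3/4}\eps\qquad\text{in }Q_\lambda.
\]
So $\lambda^{-2}u(\lambda\,\cdot)$ satisfies the same hypotheses with $\nu$ and $\lambda^{3/4}\eps$ in place of $e_n$ and $\eps$. We iterate. The normals converge geometrically, and after rotating their limit to $e_n$ we obtain
\begin{equation}\label{eq:almostcubic}
|u-\tfrac12(x_n)_+^2|\le C\eps r^{11/4}\qquad\text{in }Q_r,\quad r\le1.
\end{equation}

\textbf{Step 3.} By \eqref{eq:almostcubic} and \eqref{eq:linear} at scale $r$, there is a caloric function $h_r$, odd in $x_n$, with
\[
|w-h_r|\le Cr^2\big(\eps^2r^{3/2}+\eps r^{1+\alpha}\big)\le C\eps r^{3+\alpha}\qquad\text{in }Q^+_{r/2}.
\]
Apply interior estimates to $h_r-h_{r/2}$ for dyadic $r$. They show that the Taylor polynomials of $h_r$ of parabolic degree three converge to an odd caloric polynomial $P$. Its coefficients are bounded by $C\eps$, and $|w-P|\le C\eps|X|^{3+\alpha}$ in $Q_1^+$. By \eqref{eq:almostcubic}, $P$ has no terms of degree less than three. This proves \eqref{eq:expansion}.

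\textbf{Step 4.} It suffices to prove \eqref{eq:graph} when $r:=|X|$ is small. If $|x_n|\ge Cr^{7/4}$, it follows from \eqref{eq:almostcubic} and Lemma~\ref{lem:barrier} at scale $2r$. Otherwise let $X':=(x',0,t)$ and $\rho:=r^{1+\alpha/2}$, so that $X\in Q_{\rho/2}(X')$. In $Q_\rho(X')$ we use \eqref{eq:expansion} above $\Pi$, and the bound $u\le Cr^{7/2}$ below $\Pi$. This shows that $u$ differs from the one-dimensional solution $U_{\gamma(X'),-\infty}$ by at most
\[
C(\rho^2r+r^{3+\alpha})\le Cr\rho^2.
\]
Lemma~\ref{lem:barrier} in this cylinder then locates $\Gamma$ at height $\gamma(X')$, up to an error $Cr\rho=Cr^{2+\alpha/2}$.
\end{proof}

A normalized solution that is regular at the origin satisfies the hypotheses of Lemma~\ref{lem:flat} at some small scale. So $(A,V)$ in \eqref{eq:jet} is well defined.

\subsection{The thin limit}
Let $\eps_j\downarrow0$ and $R_j\to\infty$. Let $u_j$ be solutions in $Q_{R_j}$ such that $(g_j-1)/\eps_j\to0$ locally uniformly, and set
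\begin{equation}\label{eq:thinseq}
v_j:=\eps_j^{-1}\big(u_j-\tfrac12x_n^2\big).
\end{equation}
We call any locally uniform limit in $Q_\infty$ of such a sequence a \emph{thin limit}. Thin limits solve the parabolic thin obstacle problem, but we only use the properties listed below. The class is invariant under $v\mapsto\lambda v(R\,\cdot)$ for $\lambda,R>0$.

\begin{lemma}\label{lem:thin}
Every locally bounded sequence of the form \eqref{eq:thinseq}, and every locally bounded sequence of thin limits, has a subsequence converging locally uniformly to a thin limit. A thin limit $v$ satisfies
\[
Lv\le0,\qquad Lv=0\ \text{ outside }\Pi,\qquad v\ge0\ \text{ on }\Pi.
\]
Moreover, for unit vectors $e\perp e_n$ and $s>0$, the positive parts of the quotients
\begin{equation}\label{eq:quotients}
\frac{2v(x,t)-v(x+se,t)-v(x-se,t)}{s^2},\qquad\frac{v(x,t)-v(x,t-s^2)}{s^2}
\end{equation}
are subcaloric.
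\end{lemma}

\begin{proof}
We work in a fixed cylinder. By Lemma~\ref{lem:barrier}(i), the contact set of $u_j$ lies in a strip $\{|x_n|\le C\eps_j\}$. Hence
\[
o(1)-\eps_j^{-1}\chi_{\{|x_n|\le C\eps_j\}}\le Lv_j\le o(1).
\]
Along a subsequence, $v_j$ converges locally uniformly outside $\Pi$, and thus in $L^1$.

Let $Z=(z',0,-s)$ with $s\ge0$. By \eqref{eq:difference}, $L|v_j(\cdot+Z)-v_j|\ge-o(1)$. By the local maximum principle, the supremum of this difference is bounded by a constant times its $L^1$ norm in a larger cylinder, plus $o(1)$. So the traces of $v_j$ on $\Pi$ are equicontinuous.

On each side of $\Pi$, argue as in the proof of \eqref{eq:linear}. The function $v_j$ differs by $o(1)$ from the caloric function with the same boundary values. Hence $v_j$ is equicontinuous up to $\Pi$, and the convergence is locally uniform.

Compactness of thin limits follows by a diagonal argument. The stated properties pass to the limit from $u_j\ge0$, the bounds on $Lv_j$, and \eqref{eq:difference}.
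\end{proof}

\subsection{Convexity of the limits}
For ancient solutions the next lemma is known, see \cite{CPS04}. We give one proof for both classes.

\begin{lemma}\label{lem:convex}
An ancient solution is convex in $x$ and nonincreasing in $t$. A thin limit $v$ with $|v|\le C_v(1+|X|)^2$ is convex in $x'$ and nonincreasing in $t$.
\end{lemma}

\begin{proof}
Let $v$ be of either type. Fix a unit vector $e$, with $e\perp e_n$ if $v$ is a thin limit. Let $q_s$ be one of the two families in \eqref{eq:quotients}, and let $\mathcal D$ be the corresponding operator $-\de_{ee}$ or $\de_t$. Each $(q_s)_+$ is subcaloric. We must show that $m:=\sup_{s,X}q_s(X)\le0$.

First, $m<\infty$. This is clear for ancient solutions. For a thin limit and $R\ge\max\{1,s\}$, interior estimates give $|q_s|\le CR^2/x_n^2$ in $Q_{2R}$. Hence, by the local maximum principle with exponent $\frac14$,
\[
\sup_{Q_R}(q_s)_+\le C\Big(\fint_{Q_{2R}}(q_s)_+^{1/4}\Big)^4\le C.
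\]

Suppose that $m>0$. Let $v_\infty$ be a limit of $R_k^{-2}v(R_k\,\cdot)$ with $R_k\to\infty$. For each fixed $s$, we have $q_s(R_k\,\cdot)\to\mathcal Dv_\infty$ in distributions, so $\mathcal Dv_\infty\le m$. Given $\eps>0$, choose $s$ and $X_0$ with $q_s(X_0)>m-\eps$. With $G$ the heat kernel,
\[
\int_{\R^n}\big(m-(q_s)_+\big)(x,t)\,G(x-x_0,t_0-t)\,dx\le\eps\qquad\text{for all }t<t_0.
\]
On a compact set $E\subset\{t<0\}\setminus\Pi$ we have $|q_s(R_k\,\cdot)|\le C_E$ for large $k$, with $C_E$ independent of $s$. At such points $m-q_s\le(1+C_E/m)(m-(q_s)_+)$. Rescaling and letting $k\to\infty$, we get
\[
\int_E(m-\mathcal Dv_\infty)\le C(E,m)\,\eps.
\]
Hence $\mathcal Dv_\infty=m$ outside $\Pi$. For an ancient solution this contradicts $v_\infty\ge0$. For a thin limit, the corresponding quotients of $v_\infty$ equal $m$ on $\Pi$ too, by continuity. This contradicts $v_\infty\ge0$ on $\Pi$.
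\end{proof}

\begin{lemma}\label{lem:ancient}
Let $U$ be an ancient solution.
\begin{enumerate}
\item[(a)] If $|U-\frac12x_n^2|\le C|X|^3$ in some $Q_r^+$, then $U>0$ in $\{x_n>0\}$. If this bound holds in some $Q_r$, then $U\equiv\frac12x_n^2$.
\item[(b)] If $U=0$ on $\Pi$, then $U=U_{a,b}$ for some $-\infty\le b\le0\le a\le\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $U(x,t)=0$, Lemma~\ref{lem:convex} gives $U(sx,0)=0$ for all $s\in[0,1]$. For $x_n>0$ and small $s$, this contradicts the bound. If the bound holds on both sides, the contact set lies in $\Pi$. Then $U-\frac12x_n^2$ is caloric with quadratic growth. So it is a polynomial of degree at most two, and the bound forces it to vanish.

(b) A convex function that vanishes on $\Pi$ does not depend on $x'$. The function $|U(x,t)-U(x,t-s)|$ is bounded, subcaloric in $Q_\infty$, and zero on $\Pi$. So it is bounded by a multiple of $\operatorname{erf}(|x_n|/2\sqrt{t+T})$ for every $T>-t$, and therefore it vanishes. Thus $U=U(x_n)$, and we solve the ordinary differential equation.
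\end{proof}

\section{Proof for the Heat Operator}\label{sec:model}

\subsection{}
Let $\mathcal C:=\{(A,V):A\ge0,\ V\le0\}$. In this section we prove the following model case of Theorem~\ref{thm:general}.

\begin{theorem}\label{thm:model}
Let $u$ be a normalized solution, and let $0$ be a regular point with normal $e_n$. Then, for every $\eta>0$,
\begin{equation}\label{eq:cone}
\dist\big((A,V),\mathcal C\big)\le\eta(|A|+|V|)+C_\eta.
\end{equation}
Moreover,
\begin{equation}\label{eq:modelcubic}
|w|\le C(1+|A|+|V|)|X|^3\qquad\text{in }Q_1^+.
\end{equation}
\end{theorem}

Estimate \eqref{eq:cone} implies \eqref{eq:pinching} and \eqref{eq:mcf}. Indeed, on $\mathcal C$ we have $H-V\ge c(|A|+|V|)$. So \eqref{eq:cone} with a small fixed $\eta$ gives
\[
|A|+|V|\le C(H-V)+C,
\]
which contains \eqref{eq:mcf}. Inserting this bound in \eqref{eq:cone} gives \eqref{eq:pinching}.

\subsection{Moment formulae}
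Let $G(x,\tau):=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$. For a kernel $\psi(x,\tau)$ we write
\[
\langle v,\psi\rangle(\tau):=\int_{\R^n}v(x,-\tau)\,\psi(x,\tau)\,dx.
\]
If $\psi$ is a derivative of $G$, then $\frac d{d\tau}\langle v,\psi\rangle=\langle Lv,\psi\rangle$. Now let $\psi=\Psi(x',|x_n|,\tau)$, where $\Psi$ solves $\de_\tau\Psi=\Delta\Psi$ in $\{x_n\ge0\}$ with Gaussian decay. Then $\Delta\psi$ has a singular part on $\Pi$, and
\begin{equation}\label{eq:moment}
\frac d{d\tau}\langle v,\psi\rangle=\langle Lv,\psi\rangle-2\int_{\{x_n=0\}}v\,\de_n\Psi\,dx'.
\end{equation}
By mollification, the integrated form of \eqref{eq:moment} also holds for thin limits of polynomial growth. For these, $Lv$ is a measure of polynomial growth.

Let $\mathcal K$ be the family consisting of the kernels
\[
\pm\de^\beta G\quad(|\beta|=3,\ \beta_n\text{ odd})\qquad\text{and}\qquad\psi^*:=(\de_n^3G)(x',|x_n|,\tau).
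\]
Fix $\zeta\in C^\infty_c(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/4}$.

\begin{lemma}\label{lem:moment}
If $u$ is normalized, $\psi\in\mathcal K$ and $0<\tau\le\frac14$, then
\[
\langle\zeta w,\psi\rangle(\tau)\ge-C-C\int_{\sqrt\tau}^1\frac{\delta(r)^2}{r^2}\,dr.
\]
\end{lemma}

\begin{proof}
On $\Pi$ we have $w=u\ge0$ and $\de_n^4G=\frac3{4\tau^2}G>0$. So, for every $\psi\in\mathcal K$,
\[
\frac d{d\tau}\langle\zeta w,\psi\rangle\le\langle L(\zeta w),\psi\rangle.
\]
Writing $X=(x,-\tau)$, we have
\[
|L(\zeta w)|\le C|X|^{1+\alpha}+\chi_{\{u=0\}},\qquad|\psi|\le C|x_n|\,|X|^{-n-4},
\]
where the cutoff terms are included in $C|X|^{1+\alpha}$.

We integrate over a shell $\{r/2\le|X|\le r\}$ with $r\le\frac12$. The first term contributes at most $Cr^\alpha$. By \eqref{eq:strip}, the second contributes at most
\[
Cr^{-n-4}\cdot r^{n+1}\cdot r^2\big(\delta(2r)+r^{1+\alpha}\big)^2\le C\frac{\delta(2r)^2}r+Cr.
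\]
Now integrate the differential inequality from $\tau$ to $\frac14$. Only the dyadic shells with $r\ge\sqrt\tau$ are involved. The lemma follows, since $|\langle\zeta w,\psi\rangle(\frac14)|\le C$ and $\delta(r)\le4\delta(r')$ for $r\le r'\le2r$.
\end{proof}

\subsection{A Liouville theorem}
The next result turns the sign of the third moments into quadratic growth.

\begin{proposition}\label{prop:liouville}
Let $v$ be a thin limit with $|v|\le C_v(1+|X|)^3$. Assume that $\langle v,\psi\rangle(\tau)\ge0$ for all $\psi\in\mathcal K$ and $\tau\ge1$. Then $|v|\le C_v'(1+|X|)^2$. If in addition $v=o(|X|^2)$ as $X\to0$, then $v\equiv0$.
\end{proposition}

\begin{proof}
The measure $\mm:=-Lv\ge0$ is supported on $\Pi$. So the part $v^{\rm odd}$ of $v$ that is odd in $x_n$ is caloric. It is therefore a polynomial of parabolic degree at most three. For $|\beta|=3$ with $\beta_n$ odd, the hypothesis gives
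\[
\de^\beta v^{\rm odd}(0)=-\langle v,\de^\beta G\rangle=0.
\]
A caloric polynomial is determined by its values at $t=0$. Hence $v^{\rm odd}$ has degree at most two.

\textbf{Step 1: the Robin kernel.} For $\kappa>0$ and $x_n\ge0$ define
\[
\Psi_\kappa(x,\tau):=\int_0^\infty e^{-\kappa z}\,\de_n^3G(x',x_n+z,\tau)\,dz,\qquad\psi_\kappa:=\Psi_\kappa(x',|x_n|,\tau).
\]
Integrating by parts, $\de_n\Psi_\kappa=\kappa\Psi_\kappa-\de_n^3G$. In particular $\de_n\Psi_\kappa=\kappa\Psi_\kappa$ on $\Pi$.

We claim that $\Psi_\kappa>0$ on $\Pi$. The function $z\mapsto\de_n^3G(x',z,\tau)$ is positive for $0<z<z_0:=\sqrt{6\tau}$ and negative for $z>z_0$. So $(e^{-\kappa z}-e^{-\kappa z_0})\de_n^3G\ge0$, and
\[
\Psi_\kappa\ge-e^{-\kappa z_0}\de_n^2G=\frac{e^{-\kappa z_0}}{2\tau}\,G>0\qquad\text{on }\Pi.
\]
The definition also gives
\[
|\psi_\kappa|\le C\tau^{-1}G(x,2\tau),\qquad|\psi_\kappa-\kappa^{-1}\psi^*|=\kappa^{-1}|\de_n\Psi_\kappa|\le C\kappa^{-2}\tau^{-2}G(x,2\tau).
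\]
The second bound, the cubic growth of $v$, and $\langle v,\psi^*\rangle\ge0$ imply that
\[
\liminf_{\tau\to\infty}\langle v,\psi_\kappa\rangle(\tau)\ge0.
\]
Integrating \eqref{eq:moment} from $\tau_0$ to $\infty$, we obtain for all $\kappa,\tau_0>0$
\begin{equation}\label{eq:robin}
\begin{split}
\int_{\Pi\cap\{t<-\tau_0\}}\psi_\kappa(x,-t)\,\big(d\mm+2\kappa v\,dx'dt\big)&\le\langle v,\psi_\kappa\rangle(\tau_0)\\
&\le\frac C{\tau_0}\int_{\R^n}|v(x,-\tau_0)|\,G(x,2\tau_0)\,dx.
\end{split}
\end{equation}
Both terms on the left are nonnegative, and the last expression does not depend on $\kappa$.

\textbf{Step 2: conclusion.} A caloric function that vanishes on $\Pi$ is odd in $x_n$, because its even part has zero Cauchy data.

If $v=o(|X|^2)$, the right-hand side of \eqref{eq:robin} tends to zero with $\tau_0$. Then $\mm=0$ for $t<0$, and $v=0$ on $\Pi$. So $v=v^{\rm odd}$ is a polynomial of degree at most two, and it must vanish.

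Finally, suppose that $S(R):=R^{-2}\sup_{Q_R}|v|$ is unbounded as $R\to\infty$. Take $\bar R_k\to\infty$ with $S(\bar R_k)\to\infty$. Let $R_k$ maximize $S(R)/R^2$ over $R\ge\bar R_k$. The maximum exists because $S(R)\le CR$, and $S(R_k)\ge S(\bar R_k)$. The thin limits
\[
v_k:=\frac{v(R_k\,\cdot)}{R_k^2S(R_k)}
\]
satisfy $\sup_{Q_1}|v_k|=1$ and $\sup_{Q_R}|v_k|\le R^4$ for $R\ge1$. A subsequence converges to a thin limit $v_\infty\not\equiv0$. It is even in $x_n$, since $v^{\rm odd}$ grows quadratically. Rescaling \eqref{eq:robin} with $\tau_0=1$ and $\kappa=1/R_k$ gives
\[
\int_{\Pi\cap\{t<-R_k^{-2}\}}\psi_1(x,-t)\,\big(d\mm_k+2v_k\,dx'dt\big)\le\frac{C(v)}{S(R_k)}\to0,\qquad\mm_k:=-Lv_k.
\]
So $v_\infty$ is caloric for $t<0$ and vanishes on $\Pi$. It is then both odd and even, a contradiction.
\end{proof}

\subsection{Blow-up above the cubic rate}

\begin{proposition}\label{prop:blowup}
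Let $u_j$ be normalized solutions and $r_j\in(0,1]$. Assume that
\[
K_j:=\max_{r_j\le r\le1}\frac{\delta_j(r)}r\to\infty,\qquad\text{and set}\qquad\eps_j:=K_jr_j,\qquad v_j:=\frac{w_j(r_j\,\cdot)}{\eps_jr_j^2}.
\]
Then $r_j\to0$. Along a subsequence, $\eps_j\to\ell\in[0,\infty)$ and $v_j\to v$ locally uniformly in $Q_\infty$, where:
\begin{enumerate}
\item[(i)] $v\not\equiv0$ in $Q_1$, and $|v|\le C_v(1+|X|)^2$;
\item[(ii)] $v$ is convex in $x'$ and nonincreasing in $t$;
\item[(iii)] if $\ell=0$ then $v$ is a thin limit, and if $\ell>0$ then $\frac12x_n^2+\ell v$ is an ancient solution.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho_j\ge r_j$ attain the maximum. Then $\eps_j\le K_j\rho_j=\delta_j(\rho_j)\le C$, so $r_j\le\rho_j\to0$. Along a subsequence, $\eps_j\to\ell$ and $K_j^2u_j(K_j^{-1}\,\cdot)$ converges to an ancient solution $U$. By the definition of $K_j$,
\[
|U-\tfrac12x_n^2|\le r^3\quad\text{in }Q_r,\qquad\text{for all }r>\ell.
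\]

\textbf{Case 1: $U\not\equiv\frac12x_n^2$.} By Lemma~\ref{lem:ancient}(a), $U-\frac12x_n^2$ is not $O(|X|^3)$ at the origin. Hence $\ell>0$, and $U\not\equiv\frac12x_n^2$ in $Q_\ell$. Since $\frac12x_n^2+\eps_jv_j\to\ell^{-2}U(\ell\,\cdot)$, all the claims follow from Lemma~\ref{lem:convex}.

\textbf{Case 2: $U\equiv\frac12x_n^2$.} Then $\delta_j(s/K_j)\to0$, locally uniformly for $s\in(0,\infty)$. Since $\delta_j(\rho_j)=K_j\rho_j$ is bounded, this forces $K_j\rho_j\to0$. In particular $\ell=0$. Moreover,
\begin{equation}\label{eq:smallerror}
\frac1{K_j}\int_{\rho_j}^1\frac{\delta_j(r)^2}{r^2}\,dr=\int_{K_j\rho_j}^{K_j}\frac{\delta_j(s/K_j)^2}{s^2}\,ds\to0
\end{equation}
by dominated convergence, as the last integrand is at most $\min\{1,Cs^{-2}\}$.

Set $\hat v_j:=w_j(\rho_j\,\cdot)/(K_j\rho_j^3)$. Then
\begin{equation}\label{eq:growth}
\sup_{Q_R}|\hat v_j|\le R^3\qquad\text{for }\frac{r_j}{\rho_j}\le R\le\frac1{\rho_j},
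\end{equation}
with equality at $R=1$. The right-hand sides of $\rho_j^{-2}u_j(\rho_j\,\cdot)$ are locally $1+O(\rho_j^{1+\alpha})=1+o(K_j\rho_j)$. By Lemma~\ref{lem:thin}, a subsequence of $\hat v_j$ converges to a thin limit $\hat v\not\equiv0$ with at most cubic growth.

For $\psi\in\mathcal K$ and $\tau\ge1$, Lemma~\ref{lem:moment} and \eqref{eq:smallerror} give
\[
\langle\zeta(\rho_j\,\cdot)\hat v_j,\psi\rangle(\tau)=K_j^{-1}\langle\zeta w_j,\psi\rangle(\rho_j^2\tau)\ge-o(1).
\]
By \eqref{eq:growth} and dominated convergence, $\langle\hat v,\psi\rangle(\tau)\ge0$. So Proposition~\ref{prop:liouville} applies. Hence $\hat v$ grows quadratically and is not $o(|X|^2)$ at the origin.

Along a further subsequence $r_j/\rho_j\to s$. By \eqref{eq:growth} and the last statement, $s>0$ and $\hat v\not\equiv0$ in $Q_s$. Thus $v_j\to s^{-3}\hat v(s\,\cdot)$, and Lemma~\ref{lem:convex} gives (ii).
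\end{proof}

Since $\sup_{Q_1}|v_j|=\delta_j(r_j)/(K_jr_j)$, property (i) and an argument by contradiction show that every normalized solution satisfies
\begin{equation}\label{eq:almostmonotone}
\frac{\delta(\rho)}\rho\le C\Big(1+\frac{\delta(r)}r\Big)\qquad\text{for }0<r\le\rho\le1.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:model}}\label{sec:proofmodel}
We call $r\in(0,\eps_0]$ a \emph{splitting scale} if there is $d\in[0,r/2]$ such that
\[
u=0\ \text{ on }Q_r\cap\{x_n=-d\},\qquad|\tilde u-\tfrac12(x_n)_+^2|\le\eps_0r^2\ \text{ in }Q_r,
\]
where $\tilde u:=u\chi_{\{x_n>-d\}}$. Since $\nabla u=0$ on the contact set, $\tilde u$ is then a solution in $Q_r$. By Lemma~\ref{lem:flat}, all small $r$ are splitting scales. Let $r_u$ be the largest splitting scale of the form $2^{-k}$, and set
\[
K_u:=\max_{r_u\le r\le1}\frac{\delta(r)}r.
\]

Take $r=r_u$. Evaluating $w$ at $(-de_n,0)$ gives $\frac12d^2\le\delta(r)r^2$. Hence $|\tilde u-\frac12(x_n)_+^2|\le2\delta(r)r^2$ in $Q_r$. So Lemma~\ref{lem:flat} applies to $r^{-2}\tilde u(r\,\cdot)$ with $\eps=\min\{\eps_0,(1+2K_u)r\}$. Scaling back,
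\begin{equation}\label{eq:upper}
\begin{gathered}
|A|+|V|\le C(1+K_u),\\
|w-P_{A,V}|\le C(1+K_u)\,r_u^{-\alpha}|X|^{3+\alpha}\quad\text{in }Q_{r_u}^+.
\end{gathered}
\end{equation}
Together with the definition of $K_u$, this gives
\begin{equation}\label{eq:Kcubic}
|w|\le C(1+K_u)|X|^3\qquad\text{in }Q_1^+.
\end{equation}

\smallskip\noindent\textbf{Claim.} \emph{Let $u_j$ be as in the theorem, with $K_j:=K_{u_j}\to\infty$. Then a subsequence of $(A_j,V_j)/K_j$ converges to a nonzero element of $\mathcal C$.}
\smallskip

The Claim implies that
\begin{equation}\label{eq:lower}
K_u\le C(1+|A|+|V|).
\end{equation}
It also implies that $\dist((A,V),\mathcal C)\le\eta(|A|+|V|)$ whenever $K_u$ exceeds a constant depending on $\eta$. With \eqref{eq:upper} and \eqref{eq:Kcubic}, this proves the theorem.

To prove the Claim, apply Proposition~\ref{prop:blowup} with $r_j:=r_{u_j}$. By \eqref{eq:upper}, we may assume that $(A_j,V_j)/K_j\to(A,V)$, and then
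\begin{equation}\label{eq:limitexp}
|v-P_{A,V}|\le C|X|^{3+\alpha}\qquad\text{in }Q_1^+.
\end{equation}
So $P_{A,V}$ is the limit of $s^{-3}v(s\,\cdot)$ in $\{x_n>0\}$ as $s\downarrow0$. It is therefore convex in $x'$ and nonincreasing in $t$ there. This means that $(A,V)\in\mathcal C$.

Suppose that $(A,V)=0$. We show that $2r_j$ is a splitting scale for large $j$, which contradicts the choice of $r_j$.

\textbf{Step 1: $v=0$ in $\{x_n\ge0\}$.} The function $v$ is caloric in $\{x_n>0\}$. For $\ell=0$ this follows from Lemma~\ref{lem:thin}, and for $\ell>0$ from \eqref{eq:limitexp} and Lemma~\ref{lem:ancient}(a). Hence
\[
h:=-\de_{nn}v=\Delta_{x'}v-\de_tv
\]
is caloric and nonnegative in $\{x_n>0\}$. By \eqref{eq:limitexp} and interior estimates, $h(se_n,0)=O(s^{1+\alpha})$ as $s\downarrow0$. By Hopf's lemma, $h\equiv0$. Thus $\de_{nn}v$, $D^2_{x'}v$ and $\de_tv$ all vanish in $\{x_n>0\}$. So $v$ is a polynomial of degree at most two there, and \eqref{eq:limitexp} forces it to vanish.

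\textbf{Step 2: the lower side.} Set $\bar u_j:=r_j^{-2}u_j(r_j\,\cdot)=\frac12x_n^2+\eps_jv_j$, and denote its right-hand side by $\bar g_j$.

Suppose that $\ell=0$. In $\{x_n<0\}$ the function $v$ is caloric, has quadratic growth, and vanishes on $\Pi$. So $v=-(x_n)_-(a+b\cdot x')$. The condition $Lv\le0$ gives $a+b\cdot x'\ge0$, so $b=0$. Since $v\not\equiv0$, we have $a>0$. We set $d_j:=a\eps_j$.

Suppose that $\ell>0$. By Step 1 and Lemma~\ref{lem:ancient}(b), $\frac12x_n^2+\ell v=U_{0,-a}$ with $a\in[0,\infty]$. Again $a>0$, since $v\not\equiv0$. We set $d_j:=\min\{a,4\}$.

In both cases $r_j=o(d_j)$, and so
\[
\bar u_j=U_{0,-d_j}+o(d_j),\qquad\bar g_j=1+o(d_j)\qquad\text{in }Q_4.
\]
By Lemma~\ref{lem:barrier}(ii) at scale $4$, for large $j$ we have $\bar u_j=0$ on $Q_2\cap\{x_n=-d_j/4\}$. The part of $\bar u_j$ above this hyperplane converges to $\frac12(x_n)_+^2$ in $Q_2$. Since $r_j\to0$, the scale $2r_j$ is a splitting scale for large $j$. This proves the Claim.\qed

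\section{The Sharp Rate in the Stefan Problem}\label{sec:rate}

In this section $g\equiv1$ and $\theta=\de_tu\ge0$. For $s>0$ we write
\[
\theta_s:=\frac{u(x,t)-u(x,t-s)}s.
\]
This function is continuous and nonnegative. It vanishes on $\{u=0\}$, and it is subcaloric by \eqref{eq:difference}.

\subsection{A reverse Monneau inequality}
At a singular point, Monneau's formula \cite{Mon03} shows that the distance to a quadratic solution decreases with the scale. The next estimate goes in the opposite direction. It holds at every point of the contact set.

\begin{proposition}\label{prop:reverse}
Let $u$ be a normalized solution with $g\equiv1$ and $\de_tu\ge0$. Then
\[
\delta(\rho)\le C\big(\delta(r)+\rho\big)\qquad\text{for }0<r\le\rho\le1.
\]
\end{proposition}

\begin{proof}
Otherwise there are $u_j$ and $r_j\le\rho_j$ with $\delta_j(\rho_j)\ge js_j$, where $s_j:=\delta_j(r_j)+\rho_j$. In particular $s_j\to0$. Replace $\rho_j$ by the first radius larger than $r_j$ at which $\delta_j$ equals $\min\{js_j,\sqrt{s_j}\}$. We drop the index $j$ and write $d:=\delta(\rho)$. Using \eqref{eq:almostmonotone} for $s\ge\rho$, we have
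\begin{equation}\label{eq:setup}
d\to0,\qquad\delta(r)+\rho=o(d),\qquad\delta(s)\le Cd\max\{1,s/\rho\}\quad\text{for }r\le s\le1.
\end{equation}
Apply Proposition~\ref{prop:blowup} at scale $\rho$. By \eqref{eq:setup}, its normalizing factor $\eps_j$ is comparable to $d$. So a subsequence of $w(\rho\,\cdot)/(d\rho^2)$ converges to a thin limit $v\not\equiv0$, which has quadratic growth and is convex in $x'$. It is both nonincreasing and nondecreasing in $t$, hence stationary.

\textbf{Step 1.} For $e\perp e_n$ with $|e|\le1$, let
\[
\psi:=\de_e\de_nG-\de_n^2G=\frac{2\tau-x_n^2+(x\cdot e)x_n}{4\tau^2}\,G.
\]
We claim that $\langle v,\psi\rangle(1)\le0$. Since $Lw=-\chi_{\{u=0\}}$,
\begin{gather*}
\langle\zeta w,\psi\rangle(\rho^2)=\langle\zeta w,\psi\rangle(r^2)-\int\zeta I\,dx+O(\rho^2),\\
I(x):=\int_{r^2}^{\rho^2}\chi_{\{u(x,-\tau)=0\}}\,\psi(x,\tau)\,d\tau.
\end{gather*}
By \eqref{eq:almostmonotone}, $|\langle\zeta w,\psi\rangle(r^2)|\le C(\delta(r)+r)=o(d)$. It therefore suffices to show that $\int\zeta I\ge-Cd^2$. The claim then follows on dividing by $d$ and using dominated convergence.

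Call $(x,\tau)$ \emph{bad} if $x\in\spt\zeta$, $\tau\in[r^2,\rho^2]$, $u(x,-\tau)=0$ and $\psi(x,\tau)<0$. At a bad point $\tau<|x||x_n|\le|x|^2$. So \eqref{eq:strip} at scale $2|x|$ and \eqref{eq:setup} give
\begin{equation}\label{eq:bad}
|x_n|\le Cd|x|\max\{1,|x|/\rho\},\qquad\tau\le Cd|x|^2\max\{1,|x|/\rho\}.
\end{equation}

Suppose that $|x|\le\rho$ and that $(x,\tau)$ is bad for some $\tau$. Since $|\psi|\le C|x|^{-n-2}$, the bad times contribute at least $-Cd|x|^{-n}$ to $I(x)$. Since $\de_tu\ge0$, the point $x$ also belongs to the ice at all earlier times. In particular this holds for $\tau\in[\frac12|x|^2,|x|^2]\subset[r^2,\rho^2]$. By \eqref{eq:bad}, these times contribute at least $c|x|^{-n}$. Thus $\zeta I\ge0$ in $B_\rho$ for large $j$.

For $|x|>\rho$, we rescale by $\rho$ and use that $|\psi|\le Ce^{-|x|^2/8}$ when $|x|\ge1\ge\tau$. By \eqref{eq:bad}, the integral of $|\psi|$ over these bad points is at most
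\[
C\int_{\{|x|>1,\ |x_n|\le Cd|x|^2\}}d\,|x|^3e^{-|x|^2/8}\,dx\le Cd^2.
\]
This proves the claim.

\textbf{Step 2.} Since $v$ is stationary, $-\de_{nn}v=\Delta_{x'}v+(-\Delta v)$ is a sum of two nonnegative measures. Step 1 with $e=0$ says that this sum has nonpositive integral against $G(\cdot,1)$. So both measures vanish. Thus $v$ is a harmonic polynomial, affine in $x'$ and affine in $x_n$. Since $v(0)=0$ and $v\ge0$ on $\Pi$, we get $v=x_n(a+b\cdot x')$.

Step 1 now gives $b\cdot e\le0$ for all $e$, so $b=0$. Hence $a\ne0$, and
\[
\rho^{-2}u(\rho\,\cdot)=\tfrac12(x_n+ad)^2+o(d)\qquad\text{in }Q_1.
\]
By Lemma~\ref{lem:barrier}(i), after a reflection if $a<0$, we get $u(0)>0$. This is a contradiction.
\end{proof}

\subsection{Decay of the temperature}
The following iteration is of the type used in \cite{CF79}. What matters for us is that it is homogeneous in the constant $B$, which may be arbitrarily small.

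\begin{lemma}\label{lem:decay}
Let $u$ solve \eqref{eq:stefan}. Assume that $\theta\le B$ in $Q_1$ and that $u(x',0,0)\le B|x'|^2$ for $|x'|<1$. Then $\theta\le C(n)B\,\omega(1/r)$ in $Q_r$, for all $r\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\Theta:=\sup_{Q_1}\theta$, which we may assume positive, and $\rho:=\frac14\sqrt{\Theta/B}$. Let $\sigma$ be the uniform probability measure on
\[
\{|x'|\le\rho,\ x_n=0,\ -\tfrac12\le t\le-\tfrac14\}.
\]
For $s<\frac14$ we have $0\le\theta_s\le\Theta$ in $Q_{3/4}$. Integrating in time, $\int\theta_s\,d\sigma\le4B\rho^2=\Theta/4$. So the compact set $E:=\spt\sigma\cap\{\theta_s\le\Theta/2\}$ has $\sigma(E)\ge\frac12$.

Let $\phi$ solve $-L\phi=\chi_E\,\sigma$ in $Q_{3/4}$, with zero boundary values. It is continuous, and $\phi\ge c$ in $Q_{1/4}$ by the positivity of the Green function. Comparing with the heat kernel and integrating in time, we find $\phi\le C/k(\rho)$, where
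\[
k(\rho):=\rho^{n-2}\ \text{ if }n\ge3,\qquad k(\rho):=1/|\log\rho|\ \text{ if }n=2.
\]
The function $\Theta-\theta_s$ is nonnegative, supercaloric, and at least $\Theta/2$ on $E$. The maximum principle outside $E$ gives $\Theta-\theta_s\ge c\,k(\rho)\Theta\phi$. Letting $s\downarrow0$,
\[
\sup_{Q_{1/4}}\theta\le\big(1-c\,k(\rho)\big)\Theta.
\]

The hypotheses are preserved under $u\mapsto r^{-2}u(r\,\cdot)$. So the numbers $a_m:=B^{-1}\sup_{Q_{4^{-m}}}\theta\le1$ satisfy $a_{m+1}\le\big(1-c\,k(\sqrt{a_m}/4)\big)a_m$. If $n\ge3$, this gives
\[
a_{m+1}^{-(n-2)/2}\ge a_m^{-(n-2)/2}+c.
\]
If $n=2$, it gives $\log^2(16/a_{m+1})\ge\log^2(16/a_m)+c$. The lemma follows by summation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stefan}}
After a translation, a rotation and a rescaling by $\frac14$, we may assume that $u$ is normalized with $g\equiv1$, and that the regular point is the origin, with normal $e_n$. By Theorem~\ref{thm:model}, the estimates \eqref{eq:pinching} and \eqref{eq:mcf} hold. Since $V\ge0$, they give (i). They also give (ii) as long as $H$ is bounded above by a universal constant.

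Assume then that $H$ is large. Let $r:=r_u$, $K:=K_u$ and $\tilde u$ be as in Section~\ref{sec:proofmodel}. By \eqref{eq:mcf}, \eqref{eq:upper} and \eqref{eq:lower}, $K$ is comparable to $H$. Set $d:=Kr\le C$. Set $\rho:=cd$, with $c$ universal and so small that $\rho\le\frac12$. Then $\rho/r=cK\ge1$.

\textbf{Step 1: the temperature at scale $r$.} We have $\delta(r)\le d$. So Proposition~\ref{prop:reverse} gives
\[
\delta(s)\le Cd\qquad\text{for }r\le s\le2\rho.
\]
Since $\theta=\de_tw\ge0$, for small $s$ the average of $\theta_s$ over $Q_{3\rho/2}$ is at most $C\delta(2\rho)$. As $\theta_s$ is subcaloric, we get $\theta\le Cd$ in $Q_\rho$.

We also have $u(x',0,0)\le Cd|x'|^2$ for $|x'|<\rho$. For $|x'|\ge r$ this follows from the bound on $\delta$, and for $|x'|\le r$ from \eqref{eq:Kcubic}. Lemma~\ref{lem:decay}, applied to $\rho^{-2}u(\rho\,\cdot)$ with $B=Cd$, yields
\begin{equation}\label{eq:theta}
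\Theta:=\sup_{Q_r}\theta\le Cd\,\omega(\rho/r)\le CKr\,\omega(K).
\end{equation}

\textbf{Step 2: the speed.} The function $\bar u:=r^{-2}\tilde u(r\,\cdot)$ solves \eqref{eq:stefan}, with temperature $\bar\theta\le\Theta$. Its speed at the origin is $rV$. By \eqref{eq:graph}, there is a universal $C_2$ such that
\[
y:=x_n+C_2(|x|^2-t)\ge|x|^2-t\qquad\text{in }\{\bar u>0\}.
\]
Choose a universal $r_0\le\frac12$ such that $|\nabla y|\ge\frac12$ in $Q_{r_0}$. Then $\beta:=1-e^{-ky}$ is supercaloric in $Q_{r_0}$ for $k:=4(2n+1)C_2$. It is nonnegative on the closure of $\{\bar u>0\}$. It is at least $c$ where this closure meets the parabolic boundary of $Q_{r_0}$.

Since $\bar\theta_s$ vanishes on $\{\bar u=0\}$, the maximum principle gives $\bar\theta_s\le C\Theta\beta$ in $\{\bar u>0\}\cap Q_{r_0}$ for small $s$. By \eqref{eq:expansion}, as $s\downarrow0$,
\[
rVs+o(s)=\bar\theta_{s^2}(se_n,0)\le C\Theta s.
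\]
With \eqref{eq:theta}, we conclude that $V\le CK\omega(K)\le CH\omega(H)$.\qed

\section{Proof in the General Case}\label{sec:general}

\subsection{Normalization of the coefficients}
Let $u$ solve \eqref{eq:general}, and translate a given point of $\Gamma\cap Q_{1/2}$ to the origin. By \eqref{eq:optimal} and $u\ge0$, we have $u\le C|X|^2$ and $|\nabla u|\le C|X|$. We make three changes of variables. We keep track of their effect on $(A,V)$ when the origin is regular.

First, compose $u$ with $S:=(a^{ij}(0))^{1/2}$ and divide by $f(0)$. We then have $a^{ij}(0)=\delta^{ij}$ and $f(0)=1$. The new normal is $S\nu/|S\nu|$, and the pair $(A,V)$ becomes
\[
|S\nu|^{-1}\big(A(S\,\cdot,S\,\cdot),\,V\big).
\]
This is a linear isomorphism that preserves $\mathcal C$. Its norm and the norm of its inverse are universally bounded.

Second, multiply $u$ by $e^{-\nabla f(0)\cdot x}$. This does not change $\Gamma$ or $a^{ij}$, and it modifies the lower order coefficients within $C^\alpha$. The new right-hand side is $1+O(|X|^{1+\alpha})$.

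Third, write $u(x,t)=\hat u(y,t)$, where $y:=x+q(x)+\xi t$ and
\[
q_k(x):=-\tfrac14\big(\de_ia^{jk}+\de_ja^{ik}-\de_ka^{ij}\big)(0)\,x_ix_j,\qquad\xi_k:=b^k(0)+\Delta q_k.
\]
Then $\de_lq_k+\de_kq_l=-x_j\de_ja^{kl}(0)$. So the second order coefficients in the variables $Y=(y,t)$ are
\[
(\id+Dq)\,(a^{ij})\,(\id+Dq)^T=\id+O(|Y|^{1+\alpha}).
\]
The new drift vanishes at the origin by the choice of $\xi$, so it is $O(|Y|^\alpha)$. This last change modifies $(A,V)$ by a universally bounded amount.

Since $|D^2\hat u|\le C$, $|\nabla\hat u|\le C|Y|$ and $\hat u\le C|Y|^2$, we obtain near the origin
\[
L\hat u=1+O(|Y|^{1+\alpha})\qquad\text{in }\{\hat u>0\}.
\]
Also $L\hat u=0$ almost everywhere on $\{\hat u=0\}$. Thus, after a universal rescaling, $\hat u$ is a normalized solution in the sense of \eqref{eq:normalized}.

\subsection{Proof of Theorem~\ref{thm:general}}
Theorem~\ref{thm:model} applies to $\hat u$. The validity of \eqref{eq:cone} for all $\eta>0$ is preserved by the changes above, with new constants $C_\eta$. So \eqref{eq:cone} holds for $u$. As observed after Theorem~\ref{thm:model}, it implies \eqref{eq:pinching} and \eqref{eq:mcf}.

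For \eqref{eq:cubic}, it suffices to consider small $|X|$, and to work after the first change with $\nu=e_n$. If $x_n\ge0$, then $y$ lies within $C|X|^2$ of $x$, and hence of the half-space $\{y_n\ge0\}$. Moving $y$ by this amount changes $\hat u$ by $O(|X|^3)$. The exponential factor also changes $u$ by $O(|X|^3)$. So \eqref{eq:cubic} follows from \eqref{eq:modelcubic} and \eqref{eq:mcf}.\qed

\subsection{Proof of Corollary~\ref{cor:viscosity}}
Normalize at $X_0$, and rotate so that the outer spatial normal of $E$ is $e_n$. Any blow-up of $\hat u$ is an ancient solution that vanishes in $\{x_n\le0\}$. By Lemma~\ref{lem:ancient}(b) it equals $\frac12(x_n-a)_+^2$ with $a\in[0,\infty]$, and nondegeneracy forces $a=0$. Thus $X_0$ is regular, with the same normal as $E$.

Return to the original coordinates. The inclusion of $E$ in the contact set and \eqref{eq:jet} give
\[
-\tfrac12x'\cdot A_Ex'-V_Et\le-\tfrac12x'\cdot Ax'-Vt\qquad\text{for all }x'\text{ and all }t\le0.
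\]
Hence $A\le A_E$ and $V_E\le V$. By \eqref{eq:mcf},
\[
V_E\le V\le H+C\le H_E+C.
\]
If $u$ solves \eqref{eq:stefan}, then $V\ge0$, and so $H_E\ge-C$.\qed

\end{document}
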